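\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amssymb, amsmath, amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\kinf}{k_{\infty}}
\newcommand{\Cinf}{\mathbb{C}_{\infty}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\mathrm{Spec}}
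\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Unlikely intersections in products of\\ Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the analogue of the Zilber-Pink conjecture for subvarieties of any
dimension in a product of Drinfeld modular varieties. The ranks, the base ring
$A$ and the characteristic are arbitrary. This contains Breuer's Andr\'e-Oort
theorem for products of Drinfeld modular curves. As an application, we describe
the subvarieties in which the points of an isogeny class are Zariski-dense.
\end{abstract}

\section{Introduction}

\subsection{Basic notations}

Let $k$ be a global function field of characteristic $p$, where $p=2$ is
allowed, and let $\infty$ be a place of $k$. We write $A$ for the ring of
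elements of $k$ with no pole away from $\infty$, $\kinf$ for the completion at
$\infty$, and $\Cinf$ for the completed algebraic closure of $\kinf$. A finite
extension $E\subset\Cinf$ of $k$ is {\em imaginary} if it has only one place
above $\infty$. Drinfeld modules over fields have generic characteristic, and
their homomorphisms are taken over an algebraic closure. Our general reference
is \cite{Goss}.

The Drinfeld period domain $\Omega^r=\Omega^r_k$ consists of the injective
$\kinf$-linear maps $\omega:\kinf^r\to\Cinf$, taken up to scalars. A {\em
Drinfeld modular variety} of rank $r$ is an irreducible component of a moduli
space over $\Cinf$ of rank $r$ Drinfeld $A$-modules with level structure. It is
a quotient of $\Omega^r$ by a congruence subgroup of $\GL_r(k)$, and the
Drinfeld module at the point $[\omega]$ has a lattice $\Lambda$ with
$k\Lambda=\omega(k^r)$. Subvarieties are always closed.

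\subsection{Main results}

Let $E/k$ be imaginary, let $d\geq1$ and $b\geq0$, and let
$g:k^r\to(E^{1/p^b})^d$ be a $k$-linear isomorphism, so that $r=p^b[E:k]d$.
These data define a map
\[
\iota_{b,g}:\Omega^d_E\longrightarrow\Omega^r,\qquad
\iota_{b,g}(\omega)(v)=\omega\big(g(v)^{p^b}\big)^{1/p^b}.
\]
Let $X=X_1\times\cdots\times X_n$ be a product of Drinfeld modular varieties of
ranks $r_1,\ldots,r_n$. Choose a partition $\{1,\ldots,n\}=\coprod_cI_c$, a pair
$(E_c,d_c)$ for each $c$, and a map
$\iota_i=\iota_{b_i,g_i}:\Omega^{d_c}_{E_c}\to\Omega^{r_i}$ for each $i\in I_c$.
The image of
\begin{equation}\label{special}
\prod_c\Omega^{d_c}_{E_c}\longrightarrow X(\Cinf);\qquad
(\omega_c)_c\longmapsto\big([\iota_i(\omega_c)]\big)_{c,\,i\in I_c}
\end{equation}
is an irreducible subvariety of dimension $\sum_c(d_c-1)$, and such
subvarieties are called {\em special}. Those of dimension zero are the CM
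points.

When every $r_i=2$, either $d_c=1$, or $E_c=k$ and $b_i=0$ for all $i\in I_c$.
We then recover the products of CM points and pure special subcurves of
\cite{Breuer07}. In general the exponents $b_i$ are needed. For example,
$\omega\mapsto([\omega],[\iota_{1,g}(\omega)])$ parametrizes a curve with
infinitely many CM points in a product of varieties of ranks $2$ and $2p$.

For an irreducible subvariety $Y\subset X$, let $s(Y)$ be the least dimension of
a special subvariety containing $Y$. The {\em defect} of $Y$ is
$\delta(Y)=s(Y)-\dim Y$. Following \cite{HP}, an irreducible subvariety $Y$ of
$V\subset X$ is called {\em optimal} in $V$ if $\delta(Y')>\delta(Y)$ for every
irreducible $Y'$ with $Y\subsetneq Y'\subset V$. Our main result is the
analogue for $X$ of the Zilber-Pink conjecture.

\begin{theorem}\label{MainResult}
Let $X$ be a product of Drinfeld modular varieties. Then every subvariety
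$V\subset X$ has only finitely many optimal subvarieties.
\end{theorem}

\begin{corollary}\label{MainCor}
Let $V\subset X$ be an irreducible subvariety.
\begin{enumerate}
\item Suppose that no proper special subvariety contains $V$. Let $S$ run
through all special subvarieties. Then the union of the components of $V\cap S$
of dimension greater than $\dim V+\dim S-\dim X$ is not Zariski-dense in $V$.
\item The CM points of $V$ are Zariski-dense in $V$ if and only if $V$ is
special.
\end{enumerate}
\end{corollary}

For products of curves in odd characteristic, part (2) is due to Breuer
\cite{Breuer05,Breuer07}. For one Drinfeld modular variety it was proved by
Breuer \cite{Breuer12} when $V$ is a curve, and by Hubschmid \cite{Hubschmid}
when the CM fields are separable over $k$. Binyamini, Novikov and Saettone
\cite{BNS1,BNS2} have carried the Pila-Zannier strategy over to products of
curves, for $A=\Fq[T]$ and $q$ odd, and have proved an Ax-Schanuel theorem
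there. They propose the Zilber-Pink conjecture as a further goal, for which
their method needs new height estimates. For characteristic zero, see
\cite{HP,Papas} and the announcement \cite{OpenAI}; we use no results from
these papers. Unlike the result for curves in \cite{Breuer07}, Theorem
\ref{MainResult} comes with no effective bound.

The proof uses neither point counting nor an Ax-Schanuel theorem. On
$t$-motives, an isogeny of degree $p^H$ is a matrix of polynomials in $t$ of
degree $O(H)$. Given an optimal subvariety with large $H$, we enclose the graph
of these matrices in a variety over $\Fp$ whose degree is polynomial in $H$, and
whose dimension is as small as possible. An auxiliary polynomial bounds this
dimension from above, and Pink's open image theorem \cite{Pink} bounds it from
below. Together the two bounds force the optimal subvariety itself, spread out
over $\Fp$, to have degree polynomial in $H$. The isogeny estimate of David and
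Denis \cite{DD} shows that this degree is at least exponential in $H$.

The auxiliary polynomial is in the spirit of Bombieri and Pila \cite{BP}, and of
the function field version of their method in \cite{BCN}. The descent argument
in \S\ref{LowerSection} is modeled on the Galois theory of $t$-motives
\cite{Papanikolas}. Goursat's lemma is used in a similar way, in rank $2$, in
\cite{Breuer07} and \cite{BNS2}.

\section{Some preliminaries}

\subsection{Frobenius twists and special subvarieties}

Let $\phi$ be a Drinfeld $A$-module. Its {\em twist} $\phi^{[1]}$ is defined by
letting $\phi^{[1]}_a$ be $\phi_{a^p}$ with every coefficient replaced by its
$p$th root. We write $\phi^{[b]}$ for the $b$-fold twist. If $\phi$ has lattice
$\Lambda\subset\Cinf$, then $\phi^{[b]}$ has lattice $\Lambda^{1/p^b}$.

The field $E(\phi)=\End(\phi)\otimes_Ak$ is imaginary, and we identify it with
the field of multipliers of $k\Lambda$ in $\Cinf$. Put
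$d(\phi)=\dim_{E(\phi)}k\Lambda$. We call $\phi$ and $\psi$ {\em related} if
$\phi^{[b]}$ is isogenous to $\psi^{[b']}$ for some $b,b'\geq0$. The lattices
show that one may then take $\min(b,b')=0$, that this is an equivalence
relation, and that $d(\phi)=d(\psi)$. For a tuple of Drinfeld modules we set
\begin{equation}\label{sdef}
s(\phi^1,\ldots,\phi^n)=\sum\big(d(\phi^i)-1\big),
\end{equation}
where the sum has one term for each class of related modules.

Fix a non-constant $\theta\in A$. We may view any Drinfeld $A$-module as an
$\Fp[t]$-module, with $t$ acting as $\theta$. Since
$k\Lambda=\Fp(\theta)\Lambda$, this changes none of the notions above. Every
finitely generated extension of $\Fp(\theta)$ embeds in $\Cinf$ over
$\Fp(\theta)$, so we may use lattices for modules over any field.

The image of (\ref{special}) is algebraic for the following reason. With
$b=\max b_i$, the map factors through a product of Drinfeld modular varieties
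for the fields $E_c^{1/p^b}$. On these, each coordinate is a Frobenius morphism
followed by one of the finite inclusion morphisms of \cite[\S3]{Hubschmid}.

\begin{lemma}\label{sLemma}
For an irreducible subvariety $Y\subset X$, the number $s(Y)$ equals
(\ref{sdef}) for the Drinfeld modules at the generic point of $Y$.
\end{lemma}

\begin{proof}
First let $Y$ be a point, with lattices $\Lambda_i$. In each class of related
modules choose a member $\phi^c$ of least rank. For every $i$ in this class,
$k\Lambda_i$ is homothetic to $(k\Lambda_c)^{1/p^{b_i}}$ for some $b_i\geq0$. So
$Y$ lies on a special subvariety of dimension (\ref{sdef}). Conversely, at any
point in the image of (\ref{special}), the modules indexed by $I_c$ are related
and have $d\leq d_c$. This proves the lemma for points.

There are only countably many special subvarieties, and homomorphisms of bounded
degree are parametrized by schemes of finite type. Hence a point of $Y(\Cinf)$
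outside a suitable countable union of proper subvarieties lies on the same
special subvarieties as $Y$, and has the generic value of (\ref{sdef}). Such
points exist because $\Cinf$ is uncountable.
\end{proof}

\subsection{Reduction to families over $\Fp$}

From now on $\tau$ denotes the $p$th power map. By a {\em family} we mean a
reduced affine scheme $\VV=\Spec(R)$ of finite type over $\Fp$, an element of
$R$ which we also call $\theta$, and Drinfeld $\Fp[t]$-modules
\[
\phi^i_t=\theta+g_{i,1}\tau+\cdots+g_{i,r_i}\tau^{r_i}\in R\{\tau\},\qquad
g_{i,r_i}\in R^\times,\quad i=1,\ldots,n.
\]
A {\em point} of $\VV$ will always mean a scheme-theoretic point $\xi$ at which
$\theta$ is transcendental over $\Fp$. We write $\kappa(\xi)$ for its residue
field, $\dim\xi$ for the dimension of its closure, and $s(\xi)$ for the value of
(\ref{sdef}) at $\xi$. Put $\delta(\xi)=s(\xi)-\dim\xi$. We call $\xi$ {\em
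optimal} if $\delta(\eta)>\delta(\xi)$ for every point $\eta\neq\xi$ which
specializes to $\xi$.

\begin{theorem}\label{Families}
A family has only finitely many optimal points.
\end{theorem}

\begin{proposition}\label{reduction}
Theorem \ref{Families} implies Theorem \ref{MainResult}.
\end{proposition}

\begin{proof}
By Lemma \ref{sLemma}, defects do not change when we raise the level. So we may
assume that $X$ carries universal Drinfeld modules. Cover $V$ by finitely many
affine open sets on which their line bundles are trivial. Each of these is
$\Spec(R\otimes_{R_0}\Cinf)$, where $R_0\subset\Cinf$ is a finitely generated
$A$-algebra and $\Spec(R)$ is a family over $R_0$.

Let $Y$ be optimal in $V$, with generic point above $\xi\in\Spec(R)$. Then $\xi$
lies in the generic fibre over $R_0$, and so does every point specializing to
it. Dimensions in this fibre differ from dimensions over $\Fp$ by a constant.
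After base change to $\Cinf$, every component of the closure of $\xi$ has
$s=s(\xi)$, so by optimality $Y$ is one of these finitely many components. If
$\eta\neq\xi$ specializes to $\xi$, then $Y$ is strictly contained in a
component of the closure of $\eta$ over $\Cinf$. Hence $\xi$ is optimal, and
there are finitely many $Y$.
\end{proof}

To prove Theorem \ref{Families}, we first enlarge the family. Choose $b_0$ with
$p^{b_0}\geq\max r_i$, replace $R$ by $R^{1/p^{b_0}}$, and add all twists
$(\phi^i)^{[b]}$ with $b\leq b_0$ to the list of modules. This affects neither
the space $\VV$ nor the function $\delta$. Comparing ranks, we obtain the
following property.
\begin{equation}\label{chain}
\parbox{0.84\textwidth}{Two modules in the list are related at $\xi$ if and only
if they are joined by a chain in which each step is either an isogeny at $\xi$,
or one of the pairs $(\phi^i)^{[b]},(\phi^i)^{[b+1]}$.}
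\end{equation}
In particular, $s(\xi)$ is determined by the ranks of the modules
$\Hom(\phi^j,\phi^i)$ at $\xi$.

We keep the notation $\phi^1,\ldots,\phi^n$ for the enlarged list, and put
$r=\sum r_i$ and $\ell=r^2$. We fix a closed embedding of $\VV$ in an affine
space such that $\theta$, the $g_{i,j}$ and the $g_{i,r_i}^{-1}$ are among the
coordinates.

The degree of an affine variety is the sum of the degrees of its geometric
components, and $\deg\xi$ is the degree of the closure of $\xi$. We use three
facts from \cite{Heintz}: we have $\deg(Y\cap Y')\leq\deg Y\deg Y'$; linear
projections do not increase degrees; and $Y$ is the zero set of polynomials of
degree at most $\deg Y$.

\subsection{Homomorphisms and periods}

Let $B$ be a ring and $x\in\VV(B)$. For a matrix $F$ of polynomials or power
series in $t$, we write $F^{(\mu)}$ for the result of raising all coefficients
to the power $p^\mu$. The $t$-motive of $\phi^i$ is $B\{\tau\}$, with $t$ acting
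as right multiplication by $\phi^i_t$, see \cite{Anderson}. In the $B[t]$-basis
$1,\ldots,\tau^{r_i-1}$, left multiplication by $\tau$ is given by the companion
matrix with last row
\[
g_{i,r_i}^{-1}\,(t-\theta,\,-g_{i,1},\,\ldots,\,-g_{i,r_i-1}).
\]
Its determinant is a unit times $t-\theta$. Let $\Phi=\Phi_x(t)\in M_r(B[t])$ be
the block diagonal matrix with these $n$ blocks, and put
\[
\Phi^*=(t-\theta)\Phi^{-1}\in M_r(B[t]),\qquad\Theta=\Phi^{(1)}.
\]
The homomorphisms $u:\phi^j\to\phi^i$ over $B$ correspond to those solutions
$F\in M_r(B[t])$ of
\begin{equation}\label{homeq}
F^{(1)}\Phi=\Phi F
\end{equation}
which vanish outside the block $(i,j)$. The rows of this block are the
coordinates of $u,\ldots,\tau^{r_i-1}u$ in the $t$-motive of $\phi^j$, so
$\deg_tF\leq\deg_\tau u+r$. For any solution $F$, the matrices $G=F^{(1)}$ and
$f=G(\theta)$ satisfy
\begin{align}
G^{(1)}\Theta&=\Theta G,\label{Geq}\\
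\Phi^*(\theta)\,f\,\Phi(\theta)&=0.\label{Hodge}
\end{align}
Over a field, (\ref{Hodge}) says that $f$ preserves the column space of
$\Phi(\theta)$. This is the Hodge filtration, and it consists of one hyperplane
in each block.

Now let $x\in\VV(\Cinf)$ lie above our fixed element $\theta\in\Cinf$. Let $z_i$
be a row vector whose entries form an $\Fp[\theta]$-basis of the lattice
$\Lambda_i$ of $\phi^i$. Each entry $\lambda$ has an Anderson generating
function $\sum_{\mu\geq0}\exp_{\phi^i}(\lambda/\theta^{\mu+1})t^\mu$, and these
functions form a row vector $v_i$. Let $\Psi$ be the block diagonal matrix whose
$i$th block has rows $v_i^{(1)},\ldots,v_i^{(r_i)}$. It has the following
standard properties, see \cite[\S3]{CP}.
\begin{itemize}
\item[(P1)] $\Psi$ is meromorphic on $\Cinf$, is holomorphic and invertible at
$t=0$ and at $t=\theta$, and satisfies $\Psi^{(1)}=\Theta\Psi$.
\item[(P2)] If $F$ solves (\ref{homeq}), then
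$\Psi(\theta)^{-1}F^{(1)}(\theta)\Psi(\theta)$ is the matrix of the
corresponding map on the lattices.
\item[(P3)] The column space of $\Phi(\theta)$ is
$\Psi(\theta)\big(\bigoplus_i\ker z_i\big)$.
\item[(P4)] If $x$ is defined over $L\subset\Cinf$, then
$\Psi\in\GL_r(\bar L[[t]])$, and $\sigma(\Psi)=\Psi\rho(\sigma)$ for all
$\sigma$ in $G_L=\Aut(\bar L/L)$. Here $\rho:G_L\to\GL_r(\Fp[[t]])$ is the
representation on the sum of the Tate modules $\Lambda_i\otimes\Fp[[t]]$.
\end{itemize}
Property (P3) holds because $v_i$, which is the first row of the $i$th block of
$\Phi^{-1}\Psi$, has a simple pole at $\theta$ with residue $-z_i$.

\subsection{Isogeny heights}

For a point $\xi$, let $\EE(\xi)=\bigoplus_{i,j}\Hom(\phi^j,\phi^i)$ be the set
of solutions of (\ref{homeq}) over $\overline{\kappa(\xi)}$. It is a free
$\Fp[t]$-module of rank at most $\ell$, and its elements are defined over a
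finite separable extension of $\kappa(\xi)$. The rank of each summand can only
increase under specialization.

A {\em basis tuple} for $\xi$ is a tuple $F=(F_1,\ldots,F_\ell)$ in $\EE(\xi)$
whose non-zero members are each supported in one block and form a basis of
$\EE(\xi)\otimes\Fp(t)$. Operations on tuples are performed componentwise. The
{\em isogeny height} $H(\xi)$ is the least integer $H\geq2$ for which $\xi$ has
a basis tuple of degree at most $H$ in $t$.

Let $\VV_H$ be the affine scheme of pairs $(x,F)$, where $x\in\VV$ and $F$ is an
$\ell$-tuple of solutions of (\ref{homeq}) of degree at most $H$. Over $\VV$ it
is defined by $O(H)$ equations of bounded degree.

\begin{lemma}\label{lift}
Let $H\geq2$, and let $F$ be a basis tuple for $\xi$. Suppose that $(\xi,F)$
lies in an irreducible closed subset of $\VV_H$ whose generic point lies above
$\eta$. Then $s(\eta)=s(\xi)$ and $H(\eta)\leq H$. In particular, there are only
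finitely many optimal points of bounded isogeny height.
\end{lemma}

\begin{proof}
Every $\Fp[t]$-linear relation in the generic tuple specializes to a relation in
$F$. So the generic tuple spans a submodule of $\EE(\eta)$ of rank at least that
of $\EE(\xi)$. It follows that all ranks at $\eta$ and $\xi$ agree, which gives
the first assertion. If $\xi$ is optimal, then $\eta=\xi$. Hence every optimal
point with $H(\xi)\leq H$ lies below the generic point of one of the finitely
many components of $\VV_H$.
\end{proof}

We need the following theorem of David and Denis \cite[Th\'eor\`eme 1.3]{DD},
see also \cite[\S3]{BPR}.

\begin{theorem}\label{DDthm}
Let $\phi$ and $\psi$ be Drinfeld $\Fp[t]$-modules of rank $r$ over a finite
extension $K$ of $\Fp(\theta)$, which are isogenous over $\bar K$. Suppose that
the coefficients of $\phi_t$ have logarithmic Weil height at most $h$, where
$h\geq1$. Then there is an isogeny $\phi\to\psi$ of degree at most
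$c(p,r)\big([K:\Fp(\theta)]\,h\big)^{10(r+1)^7}$.
\end{theorem}

\begin{proposition}\label{BigDegree}
There is a constant $C$, depending only on the family, such that every point
$\xi$ satisfies $H(\xi)\leq C\log(2\deg\xi)$.
\end{proposition}

\begin{proof}
{\em Step 1.} Suppose that $\dim\xi=1$, and that $[\kappa(\xi):\Fp(\theta)]$ and
the heights of the coordinates of $\xi$ are at most $N$, where $N\geq2$. We show
that $H(\xi)=O(\log N)$.

Let $\phi$ be one of the modules at $\xi$, and let $\OO=\End(\phi)$. This is an
order, of conductor $\fc$ say, in the ring of integers $\OO_E$ of $E=E(\phi)$.
For an invertible ideal $\fa\subset\OO$, the quotient $\phi/\phi[\fa]$ is
defined over $\kappa(\xi)E$ and has lattice $\fa^{-1}\Lambda$, up to homothety.
The isogenies from $\phi$ to this quotient are the non-zero $c\in\fa^{-1}$, and
$c$ has degree $[\OO:c\fa]^{d(\phi)}$. By Theorem \ref{DDthm}, every class in
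$\Pic(\OO)$ therefore contains an integral ideal of index $N^{O(1)}$. Counting
$\Fp[t]$-submodules of $\OO$, we get $|\Pic(\OO)|\leq N^{O(1)}$.

On the other hand, if $g$ is the genus of $E$, then
$|\Pic(\OO)|\gg\big(p^g|\OO_E/\fc|^{1/r}\big)^{1/2}$ by
\cite[\S2.5]{Breuer12}. So $g$ and $\log|\OO_E/\fc|$ are $O(\log N)$. By
Riemann-Roch, every leading term at $\infty$ of pole order beyond some bound
$O(\log N)$ occurs in $\fc$. Hence $\fc$ contains a basis of $E$ over
$\Fp(\theta)$ with poles of order $O(\log N)$. These elements are endomorphisms
of degree $O(\log N)$ in $\tau$. Composing them with the isogenies given by
Theorem \ref{DDthm}, we obtain a basis tuple of degree $O(\log N)$.

{\em Step 2.} Let $\dim\xi=m+1$ and $N=2\deg\xi$. Choose coordinates
$u=(u_1,\ldots,u_m)$ which form a transcendence basis of $\kappa(\xi)$ together
with $\theta$. Every coordinate of $\xi$ satisfies an equation over
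$\Fp[\theta,u]$ of total degree at most $N$. Let $Q(\theta,u)$ be the product of
the leading coefficients of these equations. Let $b\geq1$, and let
$c\in\Fp[\theta]^m$ have entries of degree less than $b$, with
$Q(\theta,c)\neq0$. Then $\xi$ specializes to a point $\xi_c$ of dimension $1$
with $u=c$. Step~1 gives $H(\xi_c)\leq H$, for some $H=O(\log bN)$ which is
independent of $c$.

The part of $\VV_H$ above the closure of $\xi$ has degree at most
$N\cdot2^{O(H)}=(bN)^{O(1)}$. Those of its components which do not dominate this
closure lie in a hypersurface $Q'(\theta,u)=0$ of degree $(bN)^{O(1)}$. For a
suitable $b=O(\log N)$ we have $p^b>\deg QQ'$, so we can choose $c$ with
$(QQ')(\theta,c)\neq0$. A basis tuple for $\xi_c$ of degree at most $H$ then
lies on a dominating component, and Lemma \ref{lift} gives $H(\xi)\leq H$.
\end{proof}

\section{Optimal points and their degrees}

\subsection{Infinitesimal deformations}

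Let $K$ be a field and let $x\in\VV(K)$, with $\theta=\theta(x)$ transcendental.
Let $(B,\fm)$ be a complete local $K$-algebra with residue field $K$, let
$x'\in\VV(B)$ lift $x$, and put $\theta'=\theta(x')$. Write
$\Pi_{\mu,x}=\Phi_x^{(\mu)}\cdots\Phi_x^{(1)}$ and
\[
U_\mu(x,x')=\Pi_{\mu,x}(\theta')^{-1}\,\Pi_{\mu,x'}(\theta')\in\GL_r(B).
\]
The inverses exist because $\theta\neq\theta^{p^i}$ for $i\geq1$. We have
$U_{\mu+1}\equiv U_\mu$ modulo $\fm^{p^{\mu+1}}$, and we denote the limit by
$U=U(x,x')$.

\begin{lemma}\label{transport}
Suppose that $G'\in M_r(B[t])$ satisfies (\ref{Geq}) at $x'$, and let
$G\in M_r(K[t])$ be its reduction. Then $U\,G'(\theta')\,U^{-1}=G(\theta')$.
\end{lemma}

\begin{proof}
Iterating (\ref{Geq}) gives $G'^{(\mu)}\Pi_{\mu,x'}=\Pi_{\mu,x'}G'$ and
$G^{(\mu)}\Pi_{\mu,x}=\Pi_{\mu,x}G$. Moreover $G'^{(\mu)}\equiv G^{(\mu)}$
modulo $\fm^{p^\mu}$. Put $t=\theta'$ and let $\mu\to\infty$.
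\end{proof}

We apply this along an arc. Let $\xi$ be a point of dimension $m+1$, and let $F$
be a basis tuple for $\xi$ of degree at most $H(\xi)$. Let $K$ be a finite
separable extension of $\kappa(\xi)$ over which $F$ is defined, and let
$x\in\VV(K)$ be the corresponding point. Put $G=F^{(1)}$ and $f=G(\theta)$.

Write $\theta=\theta_0^{p^a}$ with $\theta_0\in\kappa(\xi)$ and $a=a(\xi)$
maximal. Then $d\theta_0\neq0$, so there are coordinates $u_1,\ldots,u_m$ of $x$
such that $\theta_0,u_1,\ldots,u_m$ is a separating transcendence basis of
$K/\Fp$. By Hensel's lemma there is a unique ring homomorphism
\begin{equation}\label{arc}
\alpha:K\longrightarrow K[[\eps]],\qquad\alpha\equiv\mathrm{id}\bmod\eps,\quad
\alpha(\theta_0)=\theta_0+\eps,\quad\alpha(u_j)=u_j.
\end{equation}
We have $\alpha(\theta)=\theta+\eps^{p^a}$. Lemma \ref{transport}, with
$x'=\alpha(x)$ and $G'=\alpha(G)$, gives
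\begin{equation}\label{KeyIdentity}
U\big(x,\alpha(x)\big)\;\alpha(f)\;U\big(x,\alpha(x)\big)^{-1}
=G(\theta+\eps^{p^a}).
\end{equation}

\subsection{Bounding inseparability}

\begin{proposition}\label{insep}
The integer $a(\xi)$ is bounded on the set of optimal points.
\end{proposition}

\begin{proof}
{\em Step 1.} For the moment let $K$ be any field, let $x\in\VV(K)$ have
$\theta$ transcendental, let $f\in M_r(K)^\ell$, and let $J$ be a set of
coordinates. Let $x'$ be the tautological point over the completed local ring of
$\VV_K$ at $x$. We define $\OO(x,f,J)$ to be the quotient of this ring by the
relations
\begin{equation}\label{leaf}
\theta'=\theta,\qquad u(x')=u(x)\ \ (u\in J),\qquad
\Phi_{x'}^*(\theta)\,U^{-1}fU\,\Phi_{x'}(\theta)=0.
\end{equation}
Its length is at least $j$ if and only if this holds modulo the $j$th power of
the ideal $(x'-x)$. The Taylor coefficients of (\ref{leaf}) are regular
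functions of $(x,f)$, so this condition defines a closed subset of the
Noetherian scheme $\VV_{\Fp(\theta)}\times M_r^\ell$. These subsets decrease
with $j$, and there are finitely many $J$. Hence there is a constant $j_0$ such
that $\OO(x,f,J)$ has positive dimension whenever its length is at least $j_0$.

{\em Step 2.} Now let $\xi$ be optimal, take $K$, $x$, $F$, $f$ and $\alpha$ as
in (\ref{arc}), and let $J=\{u_1,\ldots,u_m\}$. Suppose that $p^a\geq j_0$. By
(\ref{Hodge}) and (\ref{KeyIdentity}), the point $\alpha(x)$ satisfies
(\ref{leaf}) modulo $\eps^{p^a}$. The resulting map
$\OO(x,f,J)\to K[\eps]/(\eps^{p^a})$ is surjective, because
$\partial/\partial\theta_0$ does not kill every coordinate of $x$. So
$\OO(x,f,J)$ has positive dimension, and (\ref{leaf}) has a non-constant
solution $x'\in\VV(\bar K[[\eps]])$ lifting $x$.

{\em Step 3.} We show that $F$ lifts to $x'$. This is the usual deformation
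theory of homomorphisms. Put $B_j=\bar K[\eps]/(\eps^{p^j})$, and suppose that
$F$ lifts to a solution $F'$ of (\ref{homeq}) at $x'$ over $B_j$. Then
$G'=F'^{(1)}$ is well defined over $B_{j+1}$, and satisfies (\ref{Geq}) there.
By Lemma \ref{transport} we have $G'(\theta)=U^{-1}fU$. So (\ref{leaf}) shows
that
\[
F''=(t-\theta)^{-1}\,\Phi^*_{x'}\,G'\,\Phi_{x'}
\]
has entries in $B_{j+1}[t]$. It reduces to $F'$, hence $F''^{(1)}=G'$, and $F''$
solves (\ref{homeq}) over $B_{j+1}$.

The degrees in $\tau$ do not grow in this process. Indeed, let $c$ be the top
coefficient of a lifted isogeny between modules of rank $r_i$. Comparing leading
terms shows that $c$ is a unit times $c^{p^{r_i}}$, so $c$ is not nilpotent. In
the limit, $F$ therefore lifts to $\bar K[[\eps]]$.

Let $\eta\in\VV$ be the image under $x'$ of the generic point. It specializes to
$\xi$, and $s(\eta)=s(\xi)$ by Lemma \ref{lift}. Since $\xi$ is optimal,
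$\eta=\xi$. The coordinates of $x'$ are then algebraic over
$\Fp(\theta,u_1,\ldots,u_m)\subset\bar K$, so $x'$ is constant. This
contradiction shows that $p^a<j_0$.
\end{proof}

\subsection{The Galois action on periods}

Let $L\subset\Cinf$ be finitely generated over $\Fp(\theta)$, and let
$x\in\VV(L)$ lie above $\theta$. Fix an abstract field isomorphism
$\overline{\Fp((t))}\cong\Cinf$ with $t\mapsto\theta$, and use it to view
$\rho(G_L)$ as a subgroup of $\GL_r(\Cinf)$. Let $\Gamma$ be the identity
component of its Zariski closure. This group acts from the right on the product
$\prod_i\PP^{r_i-1}$ of projective spaces of row vectors, which contains the
{\em period point} $z=([z_i])_i$.

\begin{proposition}\label{orbit}
\begin{enumerate}
\item If $\phi^{i'}=(\phi^i)^{[1]}$, then the components $i$ and $i'$ of a point
of $z\Gamma$ determine each other.
\item We have $\dim z\Gamma\geq s(x)$.
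\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\phi$ have lattice $\Lambda$. Row vectors are $\Fp[\theta]$-linear maps
$v:\Lambda\to\Cinf$, and we extend them $\Fp[[t]]$-linearly to the Tate module.
Define $v^\sharp$ on $\Lambda^{1/p}$ by
$v^\sharp(\lambda^{1/p})=v(\lambda)^{1/p}$. The map
$\lambda\mapsto\lambda^{1/p}$ extends to a bijection of Tate modules. On torsion
points it is the $p$th root map, so it commutes with $G_L$. The formula for
$v^\sharp$ remains valid on Tate modules, because
$\Fp[[t]]=\bigoplus_{j<p}t^j\,\Fp[[t]]^p$. Therefore
\begin{equation}\label{sharp}
(v\gamma)^\sharp=v^\sharp\gamma
\end{equation}
for all $\gamma\in\rho(G_L)$. This is a Zariski-closed condition on $\gamma$, so
it holds on $\Gamma$. As $z_{i'}=z_i^\sharp$, we obtain (1).

(2) We may replace $L$ by finite extensions. For a module $\phi$ with
$E=E(\phi)$ and $d=d(\phi)$, the rational Tate module is free of rank $d$ over
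$E_t=E\otimes_{\Fp(t)}\Fp((t))$. The inclusion $E\subset\Cinf$ gives a map
$E_t\to\Cinf$, and hence a representation $\rho_\phi:G_L\to\GL_d(\Cinf)$. Its
dual is the space of $E$-linear row vectors, and this space contains the period
vector. It thus suffices to show that, for pairwise unrelated modules with
$d\geq2$, the image of $G_L$ in the product of the groups $\PGL_d(\Cinf)$ is
Zariski-dense.

After an isogeny we may assume that $\End(\phi)=\OO_E$. Let $v$ run through the
closed points of a sufficiently small normal model of $L$ over $\Fp$. Their
Frobenius elements $\sigma_v$ are equidistributed in $G_L$, by the
\v{C}ebotarev theorem \cite[Appendix B]{Pink}. We use the following results.
\begin{itemize}
\item[(a)] The image of $G_L$ is open in $\GL_d(E_t)$ \cite[Theorems 0.1 and
0.2]{Pink}.
\item[(b)] The characteristic polynomial of $\sigma_v$ over $E_t$ has
coefficients in $\OO_E$, and its roots all have the same absolute value at
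$\infty$. Their product $N_v$ generates $\fp_v^{f_v}$, where $\fp_v\subset\OO_E$
is the prime below $v$ and $f_v$ is the residue degree \cite[\S4.12]{Goss}.
\item[(c)] Two modules are isogenous if there is a non-zero $G_L$-equivariant
$\Fp((t))$-linear map between their rational Tate modules
\cite{Taguchi,Tamagawa}.
\end{itemize}

By (a), the image is dense in each factor. The factors are simple and
non-abelian, so it is enough to treat two modules $\phi$ and $\phi'$. Suppose
that the image is not dense in $\PGL_d\times\PGL_{d'}$. By Goursat's lemma its
closure is the graph of an isomorphism of abstract groups, and the two
projections are isogenies. By the classification of isogenies
\cite[\S9.6]{Springer}, we have $d=d'$, and the isomorphism is composed of an
inner automorphism, the $p^b$th power map for some $b\in\ZZ$, and possibly the
inverse transpose. By (\ref{sharp}), twisting a module replaces $\rho_\phi$ by
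its entrywise $p$th root. After twisting $\phi$ or $\phi'$ we therefore have
\[
\rho_{\phi'}\cong\chi\otimes\rho_\phi,\qquad\text{or}\qquad
d\geq3\ \text{ and }\ \rho_{\phi'}\cong\chi\otimes\rho_\phi^\vee,
\]
for a $t$-adically continuous character $\chi$. We must show that $\phi$ and
$\phi'$ are isogenous.

In both cases the numbers $\tr(\sigma_v)\tr(\sigma_v^{-1})$ are the same for the
two representations. They generate a subfield $E_1\subset E$ over $\Fp(\theta)$.
The function $\gamma\mapsto\tr(\gamma)\tr(\gamma^{-1})$ on $\GL_d$ has non-zero
differential wherever $\tr\gamma\neq0$ and $\gamma^2$ is not scalar. So by (a)
the closed subspace $E_1\otimes\Fp((t))$ contains an open subset of $E_t$, and
$E_1=E$. The same holds for $\phi'$, whence $E(\phi')=E$. By (b), the quotient
$N'_v/N_v$ of the two determinants now lies in the finite group
$\OO_E^\times$.

In the first case $\chi(\sigma_v)^d=N'_v/N_v$, so $\chi$ has finite order. After
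a finite extension of $L$ we have $\rho_\phi\cong\rho_{\phi'}$. Both
representations arise by extension of scalars from direct summands of the
rational Tate modules, belonging to the same field factor of $E_t$. So (c) gives
an isogeny.

In the second case put $a_v=N_v\tr\rho_\phi(\sigma_v^{-1})\in\OO_E$. Then
\[
\big(\tr\rho_{\phi'}(\sigma_v)\big)^d=N_vN'_v\,a_v^d/N_v^d.
\]
The left side is integral and $d\geq3$, so $\fp_v$ divides $a_v$. If $f_v=1$,
then $N_v$ divides $a_v$, while $|a_v|\leq|N_v|^{(d-1)/d}$ by (b). Thus $a_v=0$.
But $f_v=1$ whenever $\theta$ generates the residue field of $v$, and these
points have Dirichlet density $1$. Hence $\tr\rho_\phi$ vanishes identically,
contradicting (a).
\end{proof}

\subsection{Varieties of small degree}\label{SmallSection}

Suppose that Theorem \ref{Families} is false. By Lemma \ref{lift} there is a
sequence of optimal points $\xi_\nu$ with $H_\nu=H(\xi_\nu)\to\infty$. We call a
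quantity depending on $\nu$ {\em small} if it is at most $H_\nu^C$ for some $C$
independent of $\nu$. A polynomial over $\Fp$, or a variety, is small if its
degree is. We drop the index $\nu$, and all statements are made for sufficiently
large $\nu$.

With $K$, $x$, $G$ and $f$ as in (\ref{arc}), consider the points
\[
y=(x,f),\qquad w=\big(x,f,t,G(t)\big).
\]
They lie in fixed affine spaces, and have coordinates in $K$ and $K(t)$,
respectively. Among all subsequences, and all choices of small irreducible
varieties $\WW$ over $\Fp$ containing $w$ and having constant dimension, pick
one for which $\dim\WW$ is least. Let
\[
\tilde w=(\tilde x,\tilde f,\tilde t,\tilde G),\qquad
\tilde y=(\tilde x,\tilde f),
\]
where $\tilde w$ is the generic point of $\WW$.

\begin{lemma}\label{transfer}
\begin{enumerate}
\item A small polynomial vanishes at $w$ if and only if it vanishes at
$\tilde w$.
\item Let $\pi$ be a fixed rational self-map of the ambient space, over $\Fp$.
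If $\pi$ is defined at $w$ and $\pi(w)\in\WW$, then $\pi(\tilde w)\in\WW$.
\item The element $\tilde t$ is transcendental over $\Fp(\tilde y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a small polynomial vanishes at $w$ but not on $\WW$, for
infinitely many $\nu$. It then cuts out a small subvariety of $\WW$ of lower
dimension which contains $w$, contrary to the choice of $\WW$. The converse is
clear.

(2) The variety $\WW$ is the zero set of small polynomials $P$. Apply (1) to the
numerators of the functions $P\circ\pi$.

(3) Otherwise $\tilde t$ is a root of a small polynomial $P(\tilde y,\cdot)$
which is not identically zero. Then $P(y,t)=0$. As $t$ is transcendental over
$K$, all coefficients of $P$ vanish at $y$. By (1) they vanish at $\tilde y$, a
contradiction.
\end{proof}

From now on we write $t$ for $\tilde t$. Put $L_0=\Fp(\tilde x)$ and
$L=\Fp(\tilde y)$. By (1), $\tilde x$ defines a point $\eta$ of $\VV$. It
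specializes to $\xi$, and $\deg\eta\leq\deg\WW$ is small. We will compare
$\delta(\eta)$ with $\delta(\xi)$ by means of the two integers
\[
e=\trdeg(L/L_0),\qquad\beta=\trdeg\big(L(t,\tilde G)/L(t)\big).
\]

\subsection{An auxiliary polynomial}

\begin{proposition}\label{upper}
We have $\beta\leq e+\dim\eta-\dim\xi$.
\end{proposition}

\begin{proof}
Recall that $\dim\xi=m+1$, and put $c=\trdeg(L/\Fp)-m$. The claim is that
$\beta+1\leq c$. Suppose instead that $\beta\geq c$.

{\em Step 1.} Choose a separating transcendence basis of $L/\Fp$ among the
coordinates of $\tilde y$. Each remaining coordinate $y_i$ satisfies a small
irreducible equation $P_i=0$ over this basis, with
$\partial P_i/\partial y_i\neq0$ at $\tilde y$. By Lemma \ref{transfer}, these
derivatives are also non-zero at $y$, so the $dP_i$ are linearly independent
there. The derivations $\partial/\partial u_j$ of $K$ give tangent vectors at
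$y$ which are killed by the $dP_i$ and are dual to $du_1,\ldots,du_m$.
Therefore, with a new set of variables $y'=(x',f')$, the ring
\[
B=K[[y'-y]]\big/\big(P_i(y'),\ u_j(x')-u_j(x)\big)
\]
is a power series ring in $c$ variables over $K$. Let $\fm$ be its maximal
ideal. By (\ref{arc}), the substitution $y'=\alpha(y)$ defines a local
$K$-algebra homomorphism $B\to K[[\eps]]$.

{\em Step 2.} Choose entries $\tilde G_1,\ldots,\tilde G_\beta$ of the matrices
in $\tilde G$ which are algebraically independent over $L(t)$. In this proof,
the subscripts $1,\ldots,\beta$ denote the entries in the same positions of any
tuple of matrices. Put
\[
D=\big(p^a(\beta+1)H\big)^c,\qquad T=p^a(\beta+1)HD,
\]
and let $\mu$ be minimal with $p^\mu\geq T$. By Proposition \ref{insep}, the
numbers $D$, $T$ and $p^\mu$ are small. Set
\[
M(y,y')=U_\mu(x,x')\,f'\,U_\mu(x,x')^{-1}.
\]
Its entries are quotients of small polynomials in $(y,y')$, with a common
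denominator which does not vanish at $(y,y)$.

Consider the polynomials $Q\in K[t,Z_1,\ldots,Z_\beta]$ of degree less than $HD$
in $t$ and less than $D$ in each $Z_j$. They form a space of dimension
\[
HD^{\beta+1}\geq HD^{c+1}=HT^c>T^c\geq\dim_KB/\fm^T.
\]
So there is such a polynomial $Q\neq0$ with
\begin{equation}\label{aux}
Q(\theta',M_1,\ldots,M_\beta)\equiv0\bmod\fm^T.
\end{equation}

We may choose $Q$ so that its coefficients are values at $y$ of small
polynomials. To see this, clear the denominator in (\ref{aux}). The condition
then says that, modulo $(y'-y)^T$, the left side is a combination of the
$P_i(y')$ and the $u_j(x')-u_j(x)$, with multipliers of degree less than $T$.
This is a homogeneous linear system in the coefficients of $Q$ and of the
multipliers. Its size is small, and its entries are values at $y$ of small
polynomials. By Cramer's rule, its solution space is spanned by vectors whose
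entries are zero or minors of the system, up to sign. One of these vectors has
$Q\neq0$.

{\em Step 3.} Substitute $y'=\alpha(y)$ in (\ref{aux}). By (\ref{KeyIdentity}),
the polynomial
\[
Q\big(t,G_1(t),\ldots,G_\beta(t)\big)\in K[t]
\]
vanishes modulo $\eps^T$ at $t=\theta+\eps^{p^a}$. So it has a zero of order at
least $T/p^a=(\beta+1)HD$ at $\theta$. Its degree is less than $(\beta+1)HD$,
hence it is zero.

We have found a small polynomial over $\Fp$ which vanishes at $w$. By Lemma
\ref{transfer} it vanishes at $\tilde w$. The coefficients of $Q$ are not all
zero at $y$, so they are not all zero at $\tilde y$. This contradicts the
algebraic independence of $t,\tilde G_1,\ldots,\tilde G_\beta$ over $L$.
\end{proof}

\subsection{Varieties stabilized by the Galois group}\label{LowerSection}

Embed $L$ in $\Cinf$ so that $\theta(\tilde x)=\theta$, and let $\Theta$,
$\Psi$, $\rho$, $z$ and $\Gamma$ be attached to $\tilde x\in\VV(L)$.

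\begin{lemma}\label{stable}
There is a subvariety $Y\subset M_r(\Cinf)^\ell$ of dimension $\beta$, stable
under conjugation by $\Gamma$, such that $\Psi(\theta)Y\Psi(\theta)^{-1}$ is
defined over $\bar L_0$ and contains $\tilde f$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of polynomials on $M_r^\ell$ over $L(t)$ which vanish at
$\tilde G$. Let $I_N$ be its part of degree at most $N$, where $N$ is so large
that $I_N$ generates $I$.

Consider the map $\pi(y,t,G)=(y^p,t,\Theta_xG\Theta_x^{-1})$. By (\ref{Geq}),
$\pi(w)$ is the image of $w$ under the endomorphism $h\mapsto h^{(1)}$ of the
field $K(t)$, so it lies in $\WW$. By Lemma \ref{transfer} we have
$\pi(\tilde w)\in\WW$. In other words, $I_N$ is stable under
$P(G)\mapsto P^{(1)}(\Theta G\Theta^{-1})$.

Let $J$ be the span of the polynomials $Z\mapsto P(\Psi Z\Psi^{-1})$, for
$P\in I_N$, over the field of meromorphic functions of $t$. By (P1), $J$ is
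stable under $P\mapsto P^{(1)}$, so its reduced echelon basis is fixed by this
map. A meromorphic function with $h^{(1)}=h$ lies in $\Fp(t)$
\cite[\S3.3]{Papanikolas}. Hence $J$ has a basis over $\Fp(t)$. This basis
defines a variety of dimension $\beta$ over $\Fp(t)$, and we let $Y$ be its base
change along $t\mapsto\theta$.

Now expand everything at $t=0$. By (P4), an element $\sigma\in G_L$ sends
$P(\Psi Z\Psi^{-1})$ to $P(\Psi\rho(\sigma)Z\rho(\sigma)^{-1}\Psi^{-1})$, and it
fixes the above basis. So the span of this basis over $\bar L((t))$, and hence
over $\Fp((t))$, is stable under conjugation of $Z$ by $\rho(\sigma)$. Thus $Y$
is stable under $\rho(G_L)$, and therefore under $\Gamma$.

Since $\Psi\in\GL_r(\bar L_0[[t]])$, the space $I_N\otimes\bar L((t))$ has a
basis over $\bar L_0((t))$. The reduced echelon basis of $I_N$ thus has entries
in $L(t)\cap\bar L_0((t))\subset\bar L_0(t)$. So $I_N$ defines a morphism from
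$\PP^1$ to a Grassmannian over $\bar L_0$. Its value $I_N(\theta)$ at $t=\theta$
is spanned by the values at $\theta$ of the elements of $I_N$ with coefficients
in $L[t]$. As $\Psi$ is holomorphic and invertible at $\theta$, the zero set of
$I_N(\theta)$ is $\Psi(\theta)Y\Psi(\theta)^{-1}$. This variety is therefore
defined over $\bar L_0$.

Finally, putting $t=\theta$ specializes $w$ to $(x,f,\theta,f)$. By Lemma
\ref{transfer} we have $(\tilde x,\tilde f,\theta,\tilde f)\in\WW$, so
$\tilde f$ is a zero of $I_N(\theta)$.
\end{proof}

\begin{proposition}\label{lower}
We have $\beta\geq e+s(\eta)-s(\xi)$.
\end{proposition}

\begin{proof}
Let $d_i$ be the value of $d(\phi^i)$ at $\xi$. The tuple $f$ has the following
properties.
\begin{itemize}
\item[(i)] If $F_l=0$, then $f_l=0$. Otherwise $f_l$ is supported in the same
block as $F_l$, and this block of $f_l$ is invertible.
\item[(ii)] For each $i$, the common left eigenvectors of those $f_l$ which lie
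in the block $(i,i)$ form a subset of $\PP^{r_i-1}$ of dimension at most
$d_i-1$.
\end{itemize}
Both follow from (P2), applied to an embedding of $K$ in $\Cinf$. For (ii), note
that the eigenvectors are the maps $\Fp(\theta)\Lambda_i\to\Cinf$ which are
linear for one of the finitely many $\Fp(\theta)$-embeddings of $E(\phi^i)$ in
$\Cinf$.

Let $Z_0$ be the locus of $\tilde f$ over $\bar L_0$. It is irreducible of
dimension $e$. By Lemma \ref{transfer}, the vanishing conditions in (i) and the
equation (\ref{Hodge}) at $\tilde x$ hold for $\tilde f$, hence on all of $Z_0$.
The other conditions in (i) and (ii) are Zariski-open and defined over $\Fp$. As
$\tilde f$ specializes to $f$, they hold on a dense open subset
$Z_1\subset Z_0$. Put $Z=\Psi(\theta)^{-1}Z_1(\Cinf)\Psi(\theta)$. By Lemma
\ref{stable} we have $Z\subset Y$, and we obtain a morphism
\begin{equation}\label{sweep}
\Gamma\times Z\longrightarrow Y,\qquad
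(\gamma,f')\longmapsto\gamma^{-1}f'\gamma.
\end{equation}

We say that a tuple {\em preserves} $z'\in\prod_i\PP^{r_i-1}$ if its members map
$\bigoplus_i\ker z'_i$ into itself. By (\ref{Hodge}) and (P3), every $f'\in Z$
preserves $z$, so $\gamma^{-1}f'\gamma$ preserves $z\gamma$.

Fix a tuple $f''$ in the image of (\ref{sweep}). It satisfies (i) and (ii),
because $\Psi(\theta)$ and the elements of $\Gamma$ are block diagonal. Consider
the points $z'\in z\Gamma$ which $f''$ preserves. If $\phi^i$ and $\phi^j$ are
isogenous at $\xi$, then $z'_i$ and $z'_j$ determine each other, by (i). If one
is the twist of the other, the same is true by Proposition \ref{orbit}. By
(\ref{chain}), $z'$ is therefore determined by one component from each class of
modules related at $\xi$. By (ii), these points $z'$ form a set of dimension at
most $s(\xi)$.

It follows that the fibres of (\ref{sweep}) have dimension at most
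$\dim\Gamma-\dim z\Gamma+s(\xi)$. Hence $\beta=\dim Y\geq e+\dim z\Gamma-s(\xi)$,
and $\dim z\Gamma\geq s(\eta)$ by Proposition \ref{orbit}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{MainResult}}

We keep the sequence of optimal points $\xi$ chosen in \S\ref{SmallSection}.
Propositions \ref{upper} and \ref{lower} give
\[
s(\eta)-s(\xi)\leq\beta-e\leq\dim\eta-\dim\xi,
\]
that is, $\delta(\eta)\leq\delta(\xi)$. Since $\eta$ specializes to the optimal
point $\xi$, we must have $\eta=\xi$. Thus $\deg\xi$ is small. Proposition
\ref{BigDegree} now gives $H_\nu=O(\log H_\nu)$, which is impossible as
$H_\nu\to\infty$. This proves Theorem \ref{Families}, and Theorem
\ref{MainResult} follows by Proposition \ref{reduction}. \qed

\section{Application to CM points and isogeny classes}

Every irreducible subvariety $Y\subset V$ lies in an optimal subvariety of
defect at most $\delta(Y)$: take one which is maximal among those containing $Y$
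and satisfying this bound. So Theorem \ref{MainResult} has the following
consequence.

\begin{lemma}\label{dense}
Let $V\subset X$ be irreducible. If the irreducible subvarieties of $V$ of
defect at most $\delta_0$ have Zariski-dense union, then
$\delta(V)\leq\delta_0$. \qed
\end{lemma}

\begin{proof}[Proof of Corollary \ref{MainCor}]
In (1), each of the components $Y$ in question satisfies
\[
\delta(Y)\leq\dim S-\dim Y<\dim X-\dim V=\delta(V),
\]
so their union is not dense, by Lemma \ref{dense}. In (2), CM points have defect
$0$. If they are dense in $V$, then $\delta(V)=0$, so $V$ is special.
Conversely, CM points are dense in every Drinfeld modular variety
\cite{Breuer12}, and (\ref{special}) sends CM points to CM points.
\end{proof}

We also obtain an analogue of the Andr\'e-Pink-Zannier conjecture, in which CM
coordinates are allowed as well.

\begin{theorem}\label{IsogenyClasses}
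Let $\Sigma$ be a finite set of Drinfeld $A$-modules over $\Cinf$, and let
$V\subset X$ be irreducible. Suppose that $V$ has a Zariski-dense set of points
each of whose coordinates is either CM or isogenous to a member of $\Sigma$.
Then there is a subset $I\subset\{1,\ldots,n\}$ such that $V=\{x\}\times S$,
where $x$ is a point of $\prod_{i\in I}X_i$ and $S$ is a special subvariety of
$\prod_{i\notin I}X_i$.
\end{theorem}

\begin{proof}
The members of $\Sigma$ are the coordinates of a point $x_0$ in another product
$X_0$ of Drinfeld modular varieties. If $v$ belongs to the given dense set, then
the point $(v,x_0)\in X\times X_0$ has defect $s(x_0)$, by Lemma \ref{sLemma}.
So Lemma \ref{dense} gives $\delta(V\times\{x_0\})\leq s(x_0)$.

Let $I$ be the set of $i$ for which the $i$th module at the generic point of $V$
is related to a member of $\Sigma$. These modules descend to $\Cinf$, so the
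corresponding coordinates are constant on $V$. Thus $V=\{x\}\times S$ for some
subvariety $S$. Lemma \ref{sLemma} gives $s(V\times\{x_0\})=s(x_0)+s(S)$. Hence
$\delta(S)=0$, and $S$ is special.
\end{proof}

\end{document}
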